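\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\PP}{\mathbb P}
\newcommand{\aQ}{\overline{\Q}}\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newtheorem*{Question}{Question}
\newtheorem*{TheoA}{Theorem A (Alp\"oge and a collaborator)}
\newtheorem*{TheoI}{Theorem I (Optimal bound for split torsion)}
\newtheorem*{TheoII}{Theorem II (Descent of the isogeny)}
\newtheorem*{TheoIII}{Theorem III}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{notation}[proposition]{Notation}
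\numberwithin{equation}{section}

\title{The optimal bound for split torsion of elliptic curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be an elliptic curve over a number field of degree $d$, and let $p$ be a sufficiently large prime such that $E[p]\simeq\Z/p\Z\oplus\mu_p$. We show that $p\le 3d+1$. More precisely, either $p\le 2d+1$, or $p=3d+1$ and $j(E)=0$. The bound is attained for every $p\equiv1\pmod 3$. This determines the least degree of a non-cuspidal point of $X(p)$ for all large $p\not\equiv 11\pmod{12}$. The last step of the proof uses the recently announced bound $p\ll d^4$ in Serre's uniformity problem.
\end{abstract}

\section*{Introduction}

This article is about the largest primes $p$ at which the Galois representation of an elliptic curve over a field of degree $d$ can have a fixed vector. When the representation is semisimple and $p$ is large, we find the best possible bound, and the curves which attain it (Theorem~I). We deduce the least degree of a non-cuspidal point of $X(p)$ for three quarters of the primes (Section~\ref{ssec:ex}).

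We use the following notation. The letter $K$ denotes a number field of degree $d$, with absolute Galois group $G_K$, and $E$ is an elliptic curve over $K$. We write $\varphi_{E,p}$ for the representation of $G_K$ on $E[p]$, and $\chi_p$ for the cyclotomic character. We say that $E$ has \emph{split $p$-torsion} over $K$ if $\varphi_{E,p}\simeq 1\oplus\chi_p$. Implied constants are absolute, and $o(1)$ refers to $p\to\infty$.

Mazur determined the possible torsion and prime isogeny degrees over $\Q$ (see \cite{Maz}). Merel \cite{Mer} bounded the torsion in terms of $d$, and Oesterl\'e showed that a $K$-rational point of order $p$ forces $p\le(1+3^{d/2})^2$. A new proof of Merel's theorem is given in \cite{Yap}. In her answer to Kraus's question on semistable curves \cite{Kra}, David \cite{Dav} uses Oesterl\'e's inequality to rule out unramified isogeny characters. In December 2026 the following polynomial bound was announced.

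\begin{TheoA}
If $E$ has no complex multiplication, the image of $\varphi_{E,p}$ contains $\SL_2(\F_p)$ for every prime $p>2^{2^{2^{20}}}d^4$.
\end{TheoA}

We take this statement from \cite[\S1.4]{Tur}. According to \cite[footnote~1]{BMV}, the Lean formalisation of the announced proof has been validated independently by Sutherland.

The true bound for torsion should be much smaller. Hindry and Silverman \cite{HS} asked whether $\#E(K)_{\rm tors}\ll d\log\log d$. For curves with complex multiplication and large $p$, Clark, Cook and Stankewicz \cite{CCS} proved the sharp inequality $p\le3d+1$. This leads to the following question.

\begin{Question}
If $p$ is large and $E(K)$ has a point of order $p$, must $p\le 3d+1$?
\end{Question}

Derickx and Stoll \cite{DS} obtain a positive answer from conjectures on the scarcity of newforms of unexpectedly large analytic rank. We answer the question, with no hypothesis on ranks, whenever $\varphi_{E,p}$ is semisimple.

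\begin{TheoI}
There is an absolute constant $p_0$ with the following property. If $p>p_0$ and $E$ has split $p$-torsion over $K$, then one of the following holds.
\begin{enumerate}
\item $p\le 2d+1$.
\item $p=3d+1$, $j(E)=0$, and $K$ is the ray class field of $\Q(\sqrt{-3})$ modulo a prime above $p$.
\end{enumerate}
The second case occurs for every prime $p\equiv1\pmod3$.
\end{TheoI}

For example, let $p>p_0$. If $Q\in E(K)$ has order $p^2$, then $E/\langle pQ\rangle$ has split $p$-torsion, so $p\le3d+1$. If $\varphi_{E,p}=\lambda\oplus\chi_p\lambda^{-1}$ with $\lambda$ unramified at all finite places, then $p\le 3dh_K^++1$, where $h_K^+$ is the narrow class number. The corresponding bound in \cite{Dav} is exponential in $d$ and in the class number.

Theorem~I follows from Theorem~A and from the next result, whose proof does not use Theorem~A.

\begin{TheoII}
There are absolute constants $\eta>0$ and $p_1$ with the following property. Suppose that $E$ has no complex multiplication, that it has split $p$-torsion over $K$, and that $p>\max(p_1,2d+1)$. Then some curve geometrically isogenous to $E$ has a model with a rational $p$-isogeny over a field of degree less than $p^{1/4-\eta}$.
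\end{TheoII}

We do not settle the Question when $\varphi_{E,p}$ is a non-split extension. Both halves of the argument use the second stable line.

The proof estimates in two ways the N\'eron--Tate height of the sum $D$ of the conjugates of a point of $X(p)$. The use of heights is in the spirit of Demjanenko and Manin \cite{Man}. The upper bound starts from the rank zero quotient, as in \cite{Mer}, but uses no formal immersion. Kato's theorem gives a linear relation between Hecke translates of $D$. Mumford's inequality \cite{Mum} shows that nearly all its terms pair with $D$ with the same sign, so that they can be sieved. The lower bound comes from an interpolation determinant on the product of two conjugate curves. Products of elliptic curves with the graph of an isomorphism of torsion groups were used in this subject by Masser and W\"ustholz \cite{MW}.

The first section studies local heights on $X(p)$. The second collects the global tools. The third proves the theorems and ends with the extremal examples.

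\section{Local properties of the height pairing}

\begin{notation}
Let $X=X(p)$ be the modular curve over $\Q$ whose non-cuspidal points classify triples $(E,P,C)$, where $P$ has order $p$ and $E[p]=\langle P\rangle\oplus C$. A curve with split $p$-torsion over $K$ gives a point of $X(K)$, and conversely. A point $\tau$ of the upper half-plane corresponds to $(\C/(\Z\tau+\Z),\tau/p,\langle 1/p\rangle)$. Over $\Q(\zeta_p)$ the map $j:X\to\PP^1$ is Galois, with group $G=\mathrm{PSL}_2(\F_p)$ of order $\nu=p(p^2-1)/2$.

A sum $\sum_v$ runs over the places of a large enough number field $F$, with weights $[F_v:\Q_v]/[F:\Q]$. Let $\lambda_v$ be minus the logarithm of the chordal distance on $\PP^1$. Then $\sum_v\lambda_v(s,t)=h(s)+h(t)$, where $h\ge0$ is the Weil height with Euclidean norms at infinity. For $x\in X(\aQ)$ put $h(x)=h(j(x))$ and
\[
\rho_v(x)=\tfrac23\lambda_v(j(x),0)+\tfrac12\lambda_v(j(x),1728)+(1-\tfrac1p)\lambda_v(j(x),\infty).
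\]
A non-cuspidal point is \emph{ordinary} if its curve is not potentially supersingular at any place above $p$.
\end{notation}

For $x$ ordinary and $y\ne x$ we shall define numbers $g_v(x,y)$. When $j(x)\ne j(y)$ they satisfy
\begin{equation}\label{eq:norm}
\sum_{\gamma\in G}g_v(x,\gamma y)=\sum_{\gamma\in G}g_v(\gamma x,y)=\lambda_v(j(x),j(y)).
\end{equation}

\subsection{At the finite places}

Let $\cX$ be the normalisation of $\PP^1_{\Z[\zeta_p]}$ in $X$. We recall its structure from \cite[Ch.~10 and 13]{KM}. It is smooth except at the supersingular points above $p$. The fibre above $p$ is reduced. It consists of $p+1$ smooth curves, which all cross at every supersingular point and which $G$ permutes like $\PP^1(\F_p)$. The scheme is regular at the supersingular points with $j\ne0,1728$. Along each cusp $q^{1/p}$ is a parameter, and every component of a fibre contains a cusp.

An ordinary point $x$ reduces to the smooth locus. Let $i_v(x,y)\ge0$ be its intersection multiplicity with $y$, measured by $-\log|\cdot|_v$. These numbers satisfy \eqref{eq:norm}. For $v\nmid p\infty$ we put $g_v=i_v$.

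\begin{lemma}\label{lem:fin}
If $x$ is ordinary, $j(x)\neq0,1728$, and $v$ is any finite place, then
$\sum_{\gamma\ne1}i_v(x,\gamma x)=\rho_v(x)-\log|p|_v$.
\end{lemma}

\begin{proof}
Let $y$ tend to $x$ in \eqref{eq:norm}. This shows that the sum is the intersection of $x$ with the different of $j$. The horizontal part of the different contributes $\rho_v(x)$. Its vertical part is the divisor of $p$, because $dq=pt^{p-1}dt$ for $t=q^{1/p}$.
\end{proof}

\subsection{At the places above $p$}

\begin{lemma}\label{lem:ord}
Let $p\ge5$. A non-cuspidal point of $X$ of degree less than $(p-1)/2$ is ordinary.
\end{lemma}

\begin{proof}
Suppose that $(E,P,C)$ is potentially supersingular at a place with ramification index $e<(p-1)/2$. It has good reduction over a local field $K'$ with ramification index $e'=me<3(p-1)$, where $m\in\{1,2,3,4,6\}$. Normalise the valuation of $K'$ to have image $\Z$.

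The parameter of $P$ in the formal group has integral valuation, and $e'<p^2-1$. Hence the Newton polygon of $[p]$ has two slopes, $(e'-k)/(p-1)$ and $k/(p(p-1))<1$, with $k$ a positive integer. The point $P$ belongs to the first slope, so $p-1$ divides $e'-k$. The non-zero points of $C$ belong to the second and are defined over $K'(\zeta_p)$, so $p$ divides $k$. This forces $e'=2p-1$. Then $m$ is odd and $e\ge(2p-1)/3$, a contradiction.
\end{proof}

Let $v\mid p$. By symmetry, two distinct components of the fibre have an intersection number $s$ which does not depend on the pair. Here we use Mumford's rational intersection numbers on a normal surface. Each component has self-intersection $-ps$, and counting regular supersingular points gives $s\gg p$.

Let $I_x$ be the component met by $x$. Let $m_v(I,y)\ge0$ be the intersection of $y$ with a component $I$, so that $\sum_Im_v(I,y)=(\log p)/(p-1)$. We put
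\begin{equation}\label{eq:gp}
g_v(x,y)=i_v(x,y)+\frac{1}{(p+1)s}\Bigl(m_v(I_x,y)-\frac{\log p}{p^2-1}\Bigr)=i_v(x,y)+O\Bigl(\frac{\log p}{\nu}\Bigr).
\end{equation}
This satisfies \eqref{eq:norm}. The added term is the vertical correction in N\'eron's pairing. Indeed, for $z$ ordinary, the divisor $x-\nu^{-1}\sum\gamma z+I_x/((p+1)s)$ is orthogonal to every component.

\subsection{At the infinite places}

Let $\mu$ be the pull-back to $X(\C)$ of the Fubini--Study probability measure. For $v\mid\infty$, let $g_v$ be the symmetric Green function of $\mu/\nu$, with singularity $-\log|t|$ and normalised by \eqref{eq:norm}.

\begin{lemma}\label{lem:inf}
For $v\mid\infty$ we have $g_v\ge-O(\log p)/\nu$. If $j(x)\ne0,1728,\infty$, then $\sum_{\gamma\ne1}g_v(x,\gamma x)=\rho_v(x)+O(\log p)$.
\end{lemma}

\begin{proof}
The density of $\mu$ with respect to the hyperbolic measure is absolutely bounded. So Selberg's inequality $\lambda_1\ge3/16$ for $\Gamma(p)$ \cite{Sel} gives an absolute spectral gap $c>0$ for the Dirichlet form on $L^2(\mu)$.

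Let $k_t\ge0$ be the associated heat kernel. The sum $\sum_\gamma k_t(x,\gamma y)$ is the heat kernel of the sphere, so $k_1\ll1$. Therefore $|k_t-1/\nu|\ll e^{-ct}$ for $t\ge1$. Up to $O(1/\nu)$, the function $g_v$ is a fixed positive multiple of $\int_0^\infty(k_t-1/\nu)\,dt$. Splitting the integral at $t=c^{-1}\log\nu$ gives the first claim.

Fix finitely many coordinate discs in $\PP^1$ whose concentric halves cover $\PP^1$, and whose closures contain no branch point except possibly the centre. Choose such a disc $V$ with $j(x)$ in its half. Let $g^0$ be the Dirichlet Green function of $j^{-1}(V)$. The potential of $\mu/\nu$ on $j^{-1}(V)$ is $O(1/\nu)$. So the first claim and the maximum principle give $g_v-g^0\ge-O(\log p)/\nu$.

By \eqref{eq:norm}, the continuous function $g_v-g^0$ satisfies $\sum_{\gamma\in G}(g_v-g^0)(x,\gamma x)=O(1)$. Hence every partial sum is $O(\log p)$. On the component of $x$, the map $j$ has the form $t\mapsto t^e$ with $e\le p$. Thus
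\[
\sum_{\gamma\ne1}g^0(x,\gamma x)=-(e-1)\log|t(x)|+O(\log p)=\rho_v(x)+O(\log p).\qedhere
\]
\end{proof}

\section{Global properties}

\subsection{The N\'eron--Tate pairing}

Let $J$ be the Jacobian of $X$. We identify a point $x$ with the class of $x-\nu^{-1}\sum\gamma z$ in $J(\aQ)\otimes\R$, which does not depend on $z$. Cusps have class zero by the Manin--Drinfeld theorem, so this identification is compatible with Hecke correspondences. We write $\pr{\cdot}{\cdot}$ for the N\'eron--Tate pairing and $\|\cdot\|$ for its norm.

\begin{proposition}\label{prop:mum}
Let $x$ be ordinary and let $y\ne x$. Then
\begin{equation}\label{eq:mum}
\pr xy\le\frac{h(x)+h(y)+O(\log p)}{\nu}-\sum_{v\nmid p\infty}i_v(x,y).
\end{equation}
If $j(x)\ne0,1728$, then $\|x\|^2=(\frac16+O(\frac1p))h(x)+O(\log p)$.
\end{proposition}

\begin{proof}
Decompose the pairing of $x-\nu^{-1}\sum\gamma z$ and $y-\nu^{-1}\sum\gamma z'$ into N\'eron's local pairings, with $z,z'$ general ordinary points. By \eqref{eq:norm} we get
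\[
\pr xy=\frac{h(x)+h(y)}\nu-\sum_vg_v(x,y).
\]
Now \eqref{eq:mum} follows from \eqref{eq:gp} and Lemma~\ref{lem:inf}. Next, $\|x\|^2=-\sum_{\gamma\ne1}\pr x{\gamma x}$. By Lemmas~\ref{lem:fin} and~\ref{lem:inf}, this equals $(\frac23+\frac12+1-\frac1p-2+\frac2\nu)h(x)+O(\log p)$.
\end{proof}

\subsection{A linear relation between Hecke translates}

Write $\mathrm e(t)=e^{2\pi it}$. Let $M=\mat abcd$ be an integral matrix of determinant $n>0$. The point $M\tau$ corresponds to the sublattice with basis $(a\tau+b,c\tau+d)$. So it comes with an isogeny $\beta:E_{M\tau}\to E_\tau$ of degree $n$. For a function $\phi$ on $M_2(\F_p)$, let $T_n^\phi$ be the correspondence $\tau\mapsto\sum\phi(M)\,M\tau$. The sum is over the cosets $\Gamma(p)M$ of determinant $n$.

\begin{notation}
We write
\begin{itemize}
\item $T_n$ when $\phi$ is the indicator function of the matrices $\mat100*$;
\item $\Omega_n$ when $\phi(M)=\mathbf 1_{M_{11}=0}$;
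\item $R_n$ when $\phi(M)=p^{-1}\mathbf 1_{M_{11}=0}\,\mathrm e(-M_{22}/p)$.
\end{itemize}
For $t>0$ put $B(t)=\sum_n e^{-n/t}T_n/n$. Define $\Omega(t)$ and $R(t)$ from $\Omega_n$ and $R_n$ in the same way.
\end{notation}

The matrices $\pm M$ give the same point. So $R_n$ has real coefficients, bounded in absolute value by those of $\Omega_n/p$.

The curve $X$ is a quotient of $X_1(p^2)$ over $\Q$. The $T_n$ act as the usual Hecke operators of level $p^2$ on the space $\mathcal S=S_2(\Gamma(p))$, whose elements we write $f=\sum a_n(f)\mathrm e(n\tau/p)$. We denote diamond operators by $\langle u\rangle$. Transposition is the adjoint for both the Petersson and the N\'eron--Tate pairing. Hence the norm of a correspondence on $J(\aQ)\otimes\R$ is at most its norm on $\mathcal S$.

We use Kato's theorem \cite[Cor.~14.3]{Kat}: if $g$ is a newform of weight $2$ with $L(g,1)\ne0$, its abelian variety has finitely many rational points.

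\begin{proposition}\label{prop:kato}
If $tt'=p^2/4\pi^2$, then $B(t)=R(t')$ on $J(\Q)\otimes\R$.
\end{proposition}

\begin{proof}
Let $S=\mat0{-1}10$. We first show that, for $f\in\mathcal S$,
\begin{equation}\label{eq:sym}
a_n(f|T_k)=a_k(f|T_n),\qquad a_n(f|T_k|S)=a_k(f|R_n).
\end{equation}
The first identity is classical. For the second, use the representatives $\gamma\mat ab0{n/a}$, where $\gamma\in\SL_2(\F_p)$ has columns $v,w$. Summing over $b$ gives
\[
a_k(f|T_n^\phi)=\sum_{a\mid(k,n)}a\sum_\gamma a_{kn/a^2}(f|\gamma)\cdot\frac1p\sum_{b\bmod p}\phi\bigl(av\,\big|\,bv+\tfrac naw\bigr)\,\mathrm e\Bigl(\frac{kb}{ap}\Bigr).
\]
For $R_n$, the average over $b$ equals $p^{-1}\mathrm e(-nw_2/ap)$ if $av_1\equiv0$ and $v_2\equiv k/a$, and is zero otherwise. On the other hand $f|T_k|S=f|T_k^{\phi}$, where $\phi$ is the indicator function of $\mat0{-1}*0$. Apply the formula to it with $k$ and $n$ exchanged. The equation $bv+\frac kaw\equiv(-1,0)^t$ means $v_2\equiv k/a$ and $b\equiv-w_2$, so the average is the same. This proves \eqref{eq:sym}.

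Put $\mathcal L(f)=\frac{2\pi}p\int_0^\infty f(iy)\,dy$. Splitting the integral gives
\[
\mathcal L(f)=\sum_n\frac1n\bigl(e^{-n/t}a_n(f)-e^{-n/t'}a_n(f|S)\bigr).
\]
So $\Lambda=B(t)-R(t')$ satisfies $a_k(f|\Lambda)=\mathcal L(f|T_k)$ for all $k$. In particular $\Lambda$ does not depend on $t$. Letting $t\to\infty$, we see that it lies in the real Hecke algebra.

The part of $\mathcal S$ attached to a newform $g$ is spanned by $g(\tau/p)$ and, if $g$ has level $p$, by $g(\tau)$. It is stable under every $T_k$. If $L(g,1)=0$, then $\mathcal L$ vanishes on it, and hence so does $\Lambda$. Consider the isogeny factor of $J$ attached to a Galois orbit of newforms. Either $\Lambda$ is zero on it, or it has rank zero by Kato's theorem.
\end{proof}

\subsection{An interpolation determinant}

Let $x\ne y$ be non-cuspidal points of $X(\aQ)$, represented by $\tau_0$ and $\tau_0'$. Put $A=E_x\times E_y$. The degree of a curve on $A$ is the sum of the degrees of its two projections. Let
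\[
\Xi_0=\{(u\tau_0+v,\ u\tau_0'+v):u,v\in p^{-1}\Z/\Z\}\subset A .
\]

\begin{proposition}\label{prop:theta}
Suppose that $x$ is ordinary and that $h(x)=h(y)=h$. Let $\Xi\subset\Xi_0$ be a subgroup of order $N\in\{p,p^2\}$, and let $1\le b\le2$. Assume that every curve $Z\subset A$ satisfies
\begin{equation}\label{eq:sesh}
\sum_{\xi\in\Xi}\operatorname{mult}_\xi Z\le b\sqrt{N/2}\,\deg Z .
\end{equation}
Then
\[
-\pr xy\le\Bigl(\frac{4\sqrt2}3\,b^3+o(1)\Bigr)\frac{h+O(\log p)}{6\sqrt N}.
\]
\end{proposition}

\begin{proof}
Put $T=p^3$. Let $a$ be the largest multiple of $24p^2$ which is less than $T\sqrt{N/2}/b$.

\emph{Construction.} For $r\in\Z/a\Z$ and $s\ge0$ put
\[
\vartheta_r^{(s)}(\tau)=24^s\,\partial_w^s\Bigl[e^{-aE_2(\tau)w^2/24}\sum_{n\equiv r\ (a)}e^{nw}\,\mathrm e(n^2\tau/2a)\Bigr]_{w=0}.
\]
These series have integral coefficients. The factor involving $E_2$ makes the Taylor coefficients of the theta function modular (see \cite[\S\S1, 3, 5]{EZ}). Precisely, $\gamma\in\SL_2(\Z)$ acting in weight $s+\frac12$ sends the vector $(\mathrm e(rv)\vartheta^{(s)}_{r+au})_r$ to the vector attached to $(u,v)\gamma$, multiplied by the matrix of $\gamma$ in the Weil representation. The determinant of that matrix is a $24$th root of unity.

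Consider the matrix with entries
\[
\mathrm e((r+r')v)\,\vartheta^{(s)}_{r+au}(\tau)\,\vartheta^{(s')}_{r'+au}(\tau').
\]
Its $a^2$ columns are indexed by $(r,r')$. Its rows are indexed by the points $(u,v)$ of $\Xi$ and the pairs with $s+s'<T$. At $(\tau_0,\tau_0')$, a non-zero vector in its kernel would be a theta function on $A$ whose divisor has degree $2a$ and multiplicity at least $T$ along $\Xi$. This is excluded by \eqref{eq:sesh}. So some minor $F(\tau,\tau')$ of size $a^2$ does not vanish at $(\tau_0,\tau_0')$.

The function $F$ is a holomorphic modular form on $\Gamma(p)\times\Gamma(p)$, of weights $(k,k')$ with
\[
k+k'\le a^2+NT^3/3.
\]
Its translates under $\SL_2(\Z)^2$ are determinants of the same kind, so their expansions have coefficients in $\Z[\zeta_p]$. On the product of the standard fundamental domains, these translates and their Galois conjugates are bounded by $\exp O(a^2T\log p)$.

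\emph{Vanishing on the diagonal.} Each row is a holomorphic combination of rows whose entries are
\[
\sum_{n\equiv r+au,\ n'\equiv r'+au}n^sn'^{s'}\,\mathrm e\Bigl((n+n')v+\frac{n^2\tau+n'^2\tau'}{2a}\Bigr),\qquad s+s'<T.
\]
Put $m=n+n'$ and $m'=n-n'$. Then
\[
n^2\tau+n'^2\tau'=\tfrac14(m^2+m'^2)(\tau+\tau')+\tfrac12mm'(\tau-\tau'),
\]
and $(m,m')\equiv(r+r'+2au,\ r-r')+\epsilon(a,a)\pmod{2a}$ with $\epsilon\in\{0,1\}$. Expand in powers of $mm'(\tau-\tau')$. Each row becomes a combination of the vectors
\[
V_{c,l}(r,r')=\sum_{\epsilon}\mathbf 1_{r+r'+\epsilon a\equiv c\ (2a)}\sum_{m'\equiv r-r'+\epsilon a\ (2a)}m'^{\,l}\,\mathrm e\Bigl(\frac{m'^2(\tau+\tau')}{8a}\Bigr),
\]
where $c\in\Z/2a\Z$ and $l\ge0$. These vectors do not depend on the row. The coefficient of $V_{c,l}$ is divisible by $(\tau-\tau')^{\max(0,l-T)}$. A non-zero term in the multilinear expansion of $F$ uses $a^2$ distinct pairs $(c,l)$. Hence $F$ vanishes along $\tau=\tau'$ to order at least
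\[
t=a\,(a/2-T-1)^2=(1+o(1))\frac{T^3N^{3/2}}{8\sqrt2\,b^3}.
\]

\emph{Conclusion.} Let $f=F^{12}\Delta(\tau)^{-k}\Delta(\tau')^{-k'}$. The $i$th elementary symmetric function of its translates under $G\times G$ is a polynomial in $j(\tau)$ and $j(\tau')$. It has bidegree at most $(ik,ik')$ and algebraic integer coefficients. Together with the archimedean bound, this gives
\[
|f(z,y)|_v\le c_v\max(1,|j(z)|_v)^k\max(1,|j(y)|_v)^{k'},
\]
where $c_v=1$ at finite places and $c_v=\exp O(a^2T\log p)$ at infinite places.

Write $\operatorname{div}F(\cdot,y)=ty+Z'$. The divisor $Z'$ is effective, has degree at most $k\nu/12$, and avoids $x$. The product $\prod_\gamma f(\gamma z,y)$ is a polynomial in $j(z)$. Gauss's lemma and Jensen's formula, applied to it, give
\[
\sum_{z\in Z'}h(z)\le\nu\bigl(k'h/12+O(a^2T\log p)\bigr).
\]
The divisor of a modular form has class zero. Therefore, by \eqref{eq:mum},
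\[
-t\pr xy=\pr x{Z'}\le(k+k')h/12+O(a^2T\log p).
\]
Dividing by $t$ gives the result.
\end{proof}

\section{Proofs of the theorems}

Until Section~\ref{ssec:ex}, $x=(E,P,C)$ is a non-cuspidal point of $X$ without complex multiplication, and $d<(p-1)/2$ is its degree.

\subsection{Isogenous conjugates}

Let $U$ be the group of $u\in\F_p^\times/\pm1$ such that $\langle u\rangle x$ is conjugate to $x$. Then $(E,\langle P\rangle,C)$ is defined over a field of degree $d/|U|$. Let $\cN_0$ be the set of degrees, not divisible by $p^2$, of cyclic isogenies from $E$ to its conjugates. Put $\cN=\{nm^2:n\in\cN_0,\ m\ge1\}$. The first part of the next lemma uses Elkies's central curve \cite{Elk}.

\begin{lemma}\label{lem:conj}
After replacing $x$ by an isogenous point whose degree is no larger, we may assume the following.
\begin{enumerate}
\item The elements of $\cN_0$ are squarefree and form a subgroup of $\Q^\times/\Q^{\times2}$. Each of them is realised by exactly one conjugate curve.
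\item The conjugates of $x$ with a given curve carry at most $60$ pairs of lines $(\langle P'\rangle,C')$. Either line of such a pair determines the other.
\item $\sum_{n\in\cN_0}n^{-s}\le p^{o(1)}$ for each fixed $s>0$. For fixed $c>0$, the sum of $2^{\omega(n)}/n$ over the $n\in\cN\smallsetminus\{1\}$ with no prime factor $\le c\log p$ is $o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The isogeny class of $E$ is a restricted product of trees, one for each prime $\ell$. Its Galois stabiliser acts on each tree. The orbit of $E$ in a tree has a centre, which is a vertex or an edge. For every $\ell\ne p$, move $E$ to the nearest central vertex. This is an isogeny of degree prime to $p$ defined over $\Q(x)$, and we use it to transport $(P,C)$.

If two conjugates are adjacent in the tree at $p$, they are the ends of its central edge. So the Galois elements which move $E$ by at most $1$ at $p$ form a subgroup. Its orbits through $E$ have at most two elements in each tree. This proves (1).

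(2) Let $E'$ be a conjugate curve, and let $\mathcal G$ be the image of $G_{\Q(j(E'))}$ in $\mathrm{PGL}(E'[p])$. The stabiliser of a conjugate $(E',P',C')$ has index less than $p$. Its image is a diagonal subgroup of order at least $(p-1)/d>2$. Hence $p\nmid|\mathcal G|$. The stabiliser in $\mathcal G$ of either line is then cyclic, so it fixes the other line. By Dickson's classification, either $|\mathcal G|\le60$, or $\mathcal G$ is cyclic or dihedral and preserves the unordered pair of lines.

(3) A subgroup of $\cN_0$ has rank $r\le\log_2p$. By linear algebra, one can choose $r$ primes, each dividing one of its elements, such that an element is determined by which of these primes divide it. So the first sum is at most a product of $r$ factors $1+\ell^{-s}$, which is $p^{o(1)}$. For the second sum, use the subgroup of elements with no prime factor $\le c\log p$. By Mertens's theorem, the reciprocals of $r$ primes larger than $c\log p$ have sum $o(1)$. The squares contribute a factor $1+o(1)$.
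\end{proof}

\begin{notation}
Let $x_1,\dots,x_d$ be the conjugates of $x$. They are ordinary by Lemma~\ref{lem:ord}. Put
\[
D=\sum x_i,\qquad h=h(x),\qquad H=d\,(h+\log p),\qquad a_n=\pr{T_nD}D .
\]
Let $\mathcal A$ be a correspondence with non-negative coefficients, and write $\mathcal Ax_i=\sum_zm_{i,z}z$. Put
\[
W(\mathcal A)=\sum_{i,j,z}m_{i,z}|\pr z{x_j}|,\qquad \kappa(\mathcal A)=\max_i\sum_jm_{i,x_j}.
\]
\end{notation}

An isogeny of degree $n$ changes $h$ by $O(\log 2n)$ \cite{Paz}. So Proposition~\ref{prop:mum} bounds the positive terms of $\pr{\mathcal AD}D$. If $\mathcal A$ involves only determinants up to $p^3$, we get
\begin{equation}\label{eq:pos}
W(\mathcal A)+\pr{\mathcal AD}D\ll H\bigl(\kappa(\mathcal A)+p^{-2}\deg\mathcal A\bigr).
\end{equation}
In particular $a_1\ll H$. Below, all series have weights $e^{-n/t}$ with $t\le p^{2-\eta}$. Their terms with $n\ge p^2$ are negligible, and we discard them without comment.

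Suppose that a point $(E',P',C')$ of $T_nx_i$ or $\Omega_nx_i$ is conjugate to $x$, with $p^2\nmid n$. Then $n\in\cN$, and Lemma~\ref{lem:conj} determines $E'$, and hence $\pm\beta$. For $T_n$, the line $C'$ is prescribed by $\beta$, and $\beta P'=P_i$. For $\Omega_n$ with $p\nmid n$, we have $\beta P'\in C_i$. By Lemma~\ref{lem:conj}(2),
\begin{equation}\label{eq:kappa}
\kappa(\langle u\rangle T_n)\le\mathbf 1_{n\in\cN}\quad(p^2\nmid n),\qquad
\kappa(\Omega_n)\le2|U|\,\mathbf 1_{n\in\cN}\quad(p\nmid n).
\end{equation}

\subsection{Upper bound for the height of $D$}

By \cite[Theorem~1.1]{MV}, there is $\delta>0$ such that $L(g,1+iy)\ll(p(1+|y|)^2)^{1/4-\delta}$ for all newforms $g\in S_2(\Gamma_0(p))$. By Mellin inversion we can therefore fix $\eta\in(0,1/200]$ such that
\begin{equation}\label{eq:subc}
\sum_{p\nmid n}e^{-n/t}a_n(g)/n\ll p^{1/4-2\eta}\qquad(0<t\le p).
\end{equation}
In this subsection we assume that $|U|\le p^{3/4+\eta}$.

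\begin{lemma}\label{lem:dual}
For $0<t\le p$ we have $p^{-1}W(\Omega(t))\ll H(t/p+p^{-\eta})$.
\end{lemma}

\begin{proof}
For $p\mid n$, bound $\Omega_n$ by the sum over all cosets of determinant $n$. That sum is zero on $J$, has degree $2\nu\sigma(n)$, and has $\kappa\le2d$. By \eqref{eq:pos}, $W(\Omega_n)\ll p\,\sigma(n)H$. So these terms contribute $O(Ht/p)$.

Let $\Omega'$ be the part of $\Omega(t)$ with $p\nmid n$. Its degree is $O(p^2t)$. By \eqref{eq:kappa} and Lemma~\ref{lem:conj}, $\kappa(\Omega')\le|U|p^{o(1)}$. By \eqref{eq:pos}, it remains to bound $|\pr{\Omega'D}D|$.

Let $\Pi^+$ and $\Pi^-$ be the averages over the upper and the lower triangular subgroup of $G$. Then $\Omega'=\Pi^-\Omega'\Pi^+$. Lemma~\ref{lem:conj}(2) and \eqref{eq:pos} give
\[
\|\Pi^\pm D\|^2=\pr{\Pi^\pm D}D\ll|U|H/p^2 .
\]
For $p\nmid n$, the form $f|\Omega_n$ is the image of $\sum_{\gamma\in\Gamma(p)\backslash\Gamma_0(p)}f|S\gamma$ under the $n$th Hecke operator of $\Gamma_0(p)$. By \eqref{eq:subc}, the norm of $\Omega'$ is thus $O(p^{9/4-2\eta})$. Hence $|\pr{\Omega'D}D|\ll p^{1/4-2\eta}|U|H\le p^{1-\eta}H$.
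\end{proof}

\begin{lemma}\label{lem:typeI}
Put $A_k(t)=\sum_{k\mid n}e^{-n/t}a_n/n$ and $t_0=p^{2-\eta}$. Then
\[
A_1(t)\ll H(p/t+p^{-\eta})\quad(t\ge p),\qquad
\sum_{\substack{k\le p^{1/2-\eta}\\k\ \mathrm{squarefree}}}|A_k(t_0)|\le Hp^{-\eta+o(1)}.
\]
\end{lemma}

\begin{proof}
The first bound follows from Proposition~\ref{prop:kato} and Lemma~\ref{lem:dual}. For the second, the Hecke relations give
\[
A_k(t_0)=\sum_{k=k_1k_2}\frac{\mu(k_2)}k\Bigl\langle T_{k_1}\langle u\rangle B\Bigl(\frac{t_0}{k_1k_2^2}\Bigr)D,\ D\Bigr\rangle,
\]
where $\mu$ is the M\"obius function and $u$ depends on $k_2$. We have $\langle u\rangle\Omega_n=\Omega_n$. So by Proposition~\ref{prop:kato}, each term is at most $p^{-1}W(k^{-1}T_{k_1}\Omega(k_1k_2^2p^\eta))$ in absolute value.

Counting intermediate lattices gives $T_{k_1}\Omega_n=\sum_{e\mid(k_1,n)}e\,\Omega_{k_1n/e^2}$. Hence, coefficient by coefficient,
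\[
k^{-1}T_{k_1}\Omega(k_1k_2^2p^\eta)\le\sum_{k_1=ef}\frac1{ek_2}\sum_{f\mid m}\exp(-m/p^{1-\eta})\frac{\Omega_m}m .
\]
Now sum over $e$, $f$ and $k_2$. This multiplies the $m$th term of $\Omega(p^{1-\eta})$ by at most $O(\log^2p)$ times the number of divisors of $m$, which is $p^{o(1)}$. We conclude by Lemma~\ref{lem:dual}.
\end{proof}

\begin{proposition}\label{prop:upper}
We have $\log p=o(h)$ and $\|D\|^2=o(dh)$.
\end{proposition}

\begin{proof}
Put $z=\frac\eta2\log p$ and $Z=p^{1/2-2\eta}$. A sum $\sum'$ runs over the integers with no prime factor $\le z$. Let $\omega_Z(n)$ be the number of primes $\le Z$ dividing $n$. By \eqref{eq:pos} and \eqref{eq:kappa},
\begin{equation}\label{eq:an}
|a_n|+a_n\ll H\bigl(\mathbf 1_{n\in\cN}+\sigma(n)/p^2\bigr)\qquad(n<p^2).
\end{equation}

\emph{Small prime factors.} The product of the primes $\le z$ is at most $p^\eta$. So inclusion--exclusion and Lemma~\ref{lem:typeI} give
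\begin{equation}\label{eq:sieve}
\sideset{}{'}\sum e^{-n/t_0}\frac{a_n}n=o(H),\qquad
\sideset{}{'}\sum\omega_Z(n)e^{-n/t_0}\frac{a_n}n=o(H).
\end{equation}
By \eqref{eq:an} and Lemma~\ref{lem:conj}(3), the positive terms of the second sum contribute $o(H)$. Therefore
\begin{equation}\label{eq:abs}
\sideset{}{'}\sum\omega_Z(n)e^{-n/t_0}\frac{|a_n|}n=o(H).
\end{equation}

\emph{The height is large.} We use Frobenius, as in Dobrowolski's lemma \cite{Dob}. Let $\ell\notin\cN$ be a prime in $(z,Z]$, and let $\bar D$ be the reduction of $D$ modulo $\ell$. By the Eichler--Shimura relation, the reduction of $T_\ell D$ contains the Frobenius pull-back $\ell\bar D$. So $D$ and $T_\ell D$, which are disjoint over $\Q$, meet above $\ell$ in a scheme of length at least $d$. Then \eqref{eq:mum} gives $a_\ell\le-d\log\ell+O(\ell H/p^2)$. At most $\log_2p$ primes lie in $\cN$. Summing over $\ell$ in \eqref{eq:abs}, we find $d\log p=o(H)$. Thus $\log p=o(h)$ and $H\sim dh$.

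\emph{Large indices.} Put $t_1=p\sqrt{\log p}$. By Lemma~\ref{lem:typeI}, $A_1(t_0)-A_1(t_1)=o(H)$. In this difference $a_n$ has a weight between $0$ and $\min(1/n,1/t_1)\le t_1^{-1/3}n^{-2/3}$. As before, \eqref{eq:an} and Lemma~\ref{lem:conj}(3) give
\[
\sum_n\bigl(e^{-n/t_0}-e^{-n/t_1}\bigr)\frac{|a_n|}n=o(H).
\]

\emph{The index $p$.} A point $(E',P',C')$ of $T_px_i$ determines $(E_i,P_i)$, as the quotient by $C'$. By Lemma~\ref{lem:conj}(2) it therefore determines $x_i$. So $T_pD$ is a sum of $pd$ distinct ordinary points. Proposition~\ref{prop:mum} gives $\|T_pD\|^2\ll pH$, and hence $a_p\ll\sqrt p\,H$.

\emph{The remaining terms.} Let $\cP$ be the set of integers $n\ne p$ in $(1,p^{1+\eta}]$ with no prime factor $\le Z$. Put $V=\sum_{n\in\cP}e^{-n/t_1}T_nD/n$. By the three estimates above, the first relation of \eqref{eq:sieve} becomes
\begin{equation}\label{eq:last}
\|D\|^2+\pr VD=o(H).
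\end{equation}
The elements of $\cP$ are prime to $p$ and have at most two prime factors. By Mertens's theorem,
\[
\sum_{n\in\cP}\frac1n\le\log\frac{1.005}{0.49}+\Bigl(\log\frac{0.515}{0.49}\Bigr)^2+o(1)<\frac34 .
\]
Expand $\|V\|^2$ by means of $T_m^tT_n=\sum_{e\mid(m,n)}e\,\langle u\rangle T_{mn/e^2}$. The term with $e=m=n$ is $n$ times the identity, so these terms contribute at most $\frac34\|D\|^2$. By \eqref{eq:pos} and \eqref{eq:kappa}, the others contribute at most a constant times
\[
H\sum_{k\in\cN,\ k>Z}\frac1k+\frac H{p^2}\Bigl(\sum_{n\in\cP}e^{-n/t_1}\Bigr)^2 .
\]
The first sum is $o(1)$ by Lemma~\ref{lem:conj}(3). The second is $O(t_1/\log p)=o(p)$ by the upper bound sieve. Hence $\|V\|^2\le\frac34\|D\|^2+o(H)$. Now \eqref{eq:last} and the Cauchy--Schwarz inequality give $\|D\|^2=o(H)$.
\end{proof}

\subsection{Lower bound and proof of Theorem II}

\begin{proposition}\label{prop:lower}
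If $\log p=o(h)$, then $\|D\|^2\ge dh/300$ for large $p$.
\end{proposition}

\begin{proof}
Let $y\ne x$ be a conjugate of $x$. We check \eqref{eq:sesh} by the usual argument for Seshadri constants on abelian surfaces.

Let $Z$ be an irreducible curve meeting $\Xi$, and let $\tilde Z$ be the sum of its distinct translates by $\Xi$. Then $\tilde Z$ is the pull-back of an irreducible curve $Z'$ on $A/\Xi$. Let $m$ be the multiplicity of $Z'$ at $0$. We have $\sum_\xi\operatorname{mult}_\xi Z/\deg Z=Nm/\deg\tilde Z$. The Hodge index theorem and adjunction give
\[
(\deg\tilde Z)^2\ge2\tilde Z^2=2NZ'^2\ge2Nm(m-1).
\]
Consequently:
\begin{itemize}
\item[(a)] \eqref{eq:sesh} holds with $b=\sqrt2$, unless some $\tilde Z$ has $\tilde Z^2=0$ and $\deg\tilde Z<\sqrt N$;
\item[(b)] for $N=p^2$ it holds with $b=1.01$, unless some $\tilde Z$ has $\deg\tilde Z<71p$.
\end{itemize}
For (b), use the displayed inequality when $m\ge51$ and the bound on the degree when $m\le50$.

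Identify both period lattices with $\Z^2$ by the bases $(\tau_0,1)$ and $(\tau_0',1)$. If the two curves are isogenous, let $M$ be the primitive matrix of a cyclic isogeny, and put $n=\det M$. The Riemann form of $\tilde Z$ takes the pair $(\lambda,\lambda'),(\mu,\mu')$ to
\[
r_1\det(\lambda,\mu)+r_2\det(\lambda',\mu')+r_3\bigl(\det(M\lambda,\mu')+\det(\lambda',M\mu)\bigr).
\]
Here the $r_i$ are integers, $r_1,r_2\ge0$, and $r_3=0$ if the curves are not isogenous. Moreover $\deg\tilde Z=r_1+r_2$ and $\tilde Z^2=2(r_1r_2-nr_3^2)\ge0$. This form is integral on the lattice of $A/\Xi$. For $\Xi=\Xi_0$ this means
\begin{equation}\label{eq:ns}
r_1+r_3M\equiv r_2+r_3M\equiv0\pmod p,\qquad r_1+r_2+r_3\operatorname{tr}M\equiv0\pmod{p^2}.
\end{equation}
Call $y$ \emph{exceptional} if some $\tilde Z$ for $\Xi_0$ has degree less than $71p$. Then $r_3\ne0$, so the curves are isogenous and $n\le(71p)^2$. There are two cases.

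Suppose first that $M$ is not scalar modulo $p$. By \eqref{eq:ns}, $p$ divides all the $r_i$, for every $\tilde Z$. So $n\le71^2$, and $\operatorname{tr}M$ lies in a fixed bounded set of non-zero classes modulo $p$. By Lemma~\ref{lem:conj}, there are $O(1)$ choices for the curve of $y$ and its two lines. When $y$ is replaced by $\langle u\rangle y$, the trace takes the form $c_1u+c_2u^{-1}$. This takes each non-zero value at most twice, so there are $O(1)$ such points $y$. For each of them, (a) and Proposition~\ref{prop:theta} give $-\pr xy\ll h/p$.

Suppose next that $M$ is scalar modulo $p$. Then $n\in\cN_0$, $n\ne1$, and $n$ determines $y$. By Lemma~\ref{lem:conj}(3) there are $p^{o(1)}$ such points. Take now $\Xi$ of order $p$. Integrality of the Riemann form still gives $r_1\equiv r_2\pmod p$. If $\tilde Z^2=0$ and $\deg\tilde Z<\sqrt p$, then $r_1=r_2$ and $r_1^2=nr_3^2$. This is impossible, as $n$ is not a square. So (a) and Proposition~\ref{prop:theta} give $-\pr xy\ll h/\sqrt p$.

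The exceptional points thus contribute $o(h)$ to $-\sum_{y\neq x}\pr xy$. To the other conjugates, of which there are fewer than $p/2$, we apply (b) and Proposition~\ref{prop:theta}. With Proposition~\ref{prop:mum} we obtain
\[
\|D\|^2=d\,\pr xD\ge\frac{dh}6\Bigl(1-\frac{2\sqrt2}3(1.01)^3-o(1)\Bigr).
\]
The result follows, since $\frac{2\sqrt2}3(1.01)^3<0.972$.
\end{proof}

\begin{proof}[Proof of Theorem II]
The curve $E$ gives a point of $X$ of degree less than $(p-1)/2$. Replace it as in Lemma~\ref{lem:conj}. If $p$ is large and $|U|\le p^{3/4+\eta}$, then Propositions~\ref{prop:upper} and~\ref{prop:lower} contradict each other. Hence $|U|>p^{3/4+\eta}$. The new curve and its two subgroups of order $p$ are then defined over a field of degree less than $p^{1/4-\eta}$.
\end{proof}

\subsection{Proof of Theorem I and extremal examples}\label{ssec:ex}

Let $F=\Q(\sqrt{-3})$ or $\Q(i)$, and let $w$ be its number of units. Let $p=\mathfrak p\bar{\mathfrak p}$ be split in $F$, and let $E_0/F$ have endomorphism ring $\mathcal O_F$. The ray class field modulo $\mathfrak p$ has degree $2(p-1)/w$ over $\Q$. Over this field, Galois acts on $E_0[\mathfrak p]$ through $\mathcal O_F^\times$. A twist of $E_0$ therefore has $E_0[\mathfrak p]\simeq\Z/p\Z$ and $E_0[\bar{\mathfrak p}]\simeq\mu_p$. This gives split $p$-torsion in degree $(p-1)/3$ when $p\equiv1\pmod3$, and in degree $(p-1)/2$ when $p\equiv1\pmod4$.

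\begin{proof}[Proof of Theorem I]
Let $p>2d+1$ be large. If $E$ has no complex multiplication, Theorems~II and~A give $p\ll p^{1-4\eta}$, which is false. This is the only use of Theorem~A.

So $E$ has multiplication by an order with $w$ units in an imaginary quadratic field $F$. By Silverberg's inequality \cite{Sil}, a $K$-rational point of order $p$ forces $p-1\le wd$. Hence $w\in\{4,6\}$, and the order is $\mathcal O_F$.

If $P$ generated $E[p]$ over $\mathcal O_F$, then $KF$ would contain $\zeta_p$. This is impossible, since $2d<p-1$. So $p$ splits in $F$, and $\langle P\rangle=E[\mathfrak p]$ for a prime $\mathfrak p$ above $p$. As this subgroup is stable under $G_K$, we have $F\subset K$. Then $K$ contains the ray class field modulo $\mathfrak p$, so $2(p-1)/w$ divides $d$. Since $d<(p-1)/2$, we get $w=6$ and $d=(p-1)/3$.
\end{proof}

Theorem~I and the examples above give the following statement.

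\begin{TheoIII}
Let $p>p_0$. The least degree over $\Q$ of a non-cuspidal point of $X(p)$ is $(p-1)/3$ if $p\equiv1\pmod3$, and $(p-1)/2$ if $p\equiv5\pmod{12}$. It is at least $(p-1)/2$ if $p\equiv11\pmod{12}$.
\end{TheoIII}

\end{document}
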